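\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\tP}{\widetilde P}
\newcommand{\tM}{\widetilde M}
\newcommand{\tX}{\widetilde X}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fil}{\operatorname{Fil}}
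\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{Crystalline Comparison for Geometric $p$-adic Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-abelian crystalline comparison theorem for $p$-adic local systems that carry no arithmetic structure.
On the generic fiber of a smooth or semistable formal scheme over $\cO_{\mathbb C_p}$, and for $p>2r+1$, all $\Qp$-local systems of rank $r$ are classified by admissible twistor $F$-isocrystals.
These are families of flat connections over the Fargues--Fontaine curve, with one simple pole, glued by the crystalline Frobenius.
Neither smallness nor liftability is assumed, and the bound on $r$ is sharp.
The proof rests on a purity theorem, valid in every rank, which reduces the question to the generic points of the special fiber.
For smooth projective schemes over the Witt vectors, we show that a single connection in the family determines the representation and detects its irreducibility.
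\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p\geq5$ be a prime and put $C=\mathbb C_p$.
Let $X$ be a separated $p$-adic formal scheme over $\cO_C$ which is \emph{semistable}, in the sense that it is covered by affine opens that are \'etale over
\begin{equation}\label{eq:chart}
\Spf\cO_C\langle T_0,\dots,T_m,T_{m+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_m-\pi),
\qquad 0<|\pi|<1 .
\end{equation}
The smooth case is $m=0$.
We do not require $X$ to be proper, or even quasi-compact.
Write $X_C$ for its generic fiber.
Local systems on $X_C$ are taken in the pro-\'etale sense, so they need not contain a global lattice.
For a generic point $\eta$ of the special fiber, let $F_\eta$ be the fraction field of the $p$-adically completed strict henselization of $X$ at $\eta$.
Its absolute Galois group $G_\eta$ is the \emph{inertia group} at $\eta$.

In \cite{LY}, Liu and Yang study log crystalline local systems on a smooth proper pair over the integers of a $p$-adic field.
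They show that the associated log $F$-isocrystal determines the representation of the geometric fundamental group and detects its irreducibility.
They deduce that, for fixed rank and coefficient field, only finitely many absolutely irreducible representations arise in this way.
Thus filtered $F$-isocrystals reach very few points of the $p$-adic character variety.
By contrast, the abelian crystalline comparison describes every class in $H^1(X_C,\Qp)$, whether or not it is fixed by Galois.
We look for the corresponding description of $H^1(X_C,\mathrm{GL}_r(\Qp))$.

The model is Simpson's description of complex local systems by variations of twistor structure \cite{Sim97}, with the Fargues--Fontaine curve in place of the twistor line.
Let $Y_I$ be the closed annulus in $\Spa A_{\inf}$ fixed in Section~\ref{sec:twistor}.
It contains the point $\infty=\{\xi=0\}$, and gluing its two boundary circles by Frobenius gives the curve.
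Suppose for a moment that $X$ comes from a smooth formal scheme $X_0$ over $W(k)$, with $k$ finite.
A \emph{twistor $F$-isocrystal} then consists of
\begin{itemize}
\item a vector bundle $M$ on $X_0\times Y_I$;
\item an integrable connection $\nabla:M\to\xi^{-1}M\otimes\Omega^1_{X_0}$ relative to $Y_I$, whose Taylor series converges at distance $|\xi|$;
\item an isomorphism between the restriction of $(M,\nabla)$ to one boundary circle and the crystalline Frobenius pullback of its restriction to the other.
\end{itemize}
Filtered $F$-isocrystals give the constant examples, through the Rees construction.
In Section~\ref{sec:twistor} we define these objects for every $X$, without choosing a lift.
The fiber of a twistor $F$-isocrystal at a geometric point of $X_C$ is a vector bundle on a Fargues--Fontaine curve.
We call the object \emph{admissible} if all these bundles are semistable of slope zero.
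An admissible object $\cM$ gives a $\Qp$-local system $\mathbb V(\cM)$ of the same rank, and local systems of this form are called \emph{twistor-crystalline}.

Our main result says that in low rank every local system is of this form.

\begin{theorem}[Crystalline comparison]\label{thm:main}
The functor $\mathbb V$ is fully faithful.
Its essential image contains the following local systems on $X_C$.
\begin{enumerate}
\item Every $L$-local system of rank $r$, where $L/\Qp$ is finite of ramification index $e$ and $p>2er+1$.
\item Every $\mathbb T[1/p]$, where $\mathbb T$ is a $\Zp$-local system of any rank such that all the groups $G_\eta$ act trivially on $\mathbb T/p$.
\end{enumerate}
In particular, for $p>2r+1$ there is an equivalence of categories
\[
\left\{\begin{array}{c}\text{admissible twistor $F$-isocrystals}\\ \text{of rank $r$ on $X$}\end{array}\right\}
\xrightarrow{\ \sim\ }
\left\{\begin{array}{c}\text{$\Qp$-local systems}\\ \text{of rank $r$ on $X_C$}\end{array}\right\}.
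\]
\end{theorem}

The equivalence fails for $p=2r+1$; see Remark~\ref{rem:sharp}.
The functor $\mathbb V$ is canonical, so it commutes with the Galois group when $X$ is defined over a $p$-adic field.
For $X_0$ smooth and proper over $W(k)$, the theorem therefore reconstructs all representations of $\pi_1(X_C)$ in $\mathrm{GL}_r(\Qp)$, together with the Galois action on them, from connections and Frobenius.
On the left-hand side Galois acts only through $Y_I$.
This is a non-abelian form of Grothendieck's mysterious functor.

The main step holds in every rank.

\begin{theorem}[Purity]\label{thm:purity}
Let $X'\subset X$ be a dense open formal subscheme.
A $\Qp$-local system on $X_C$ is twistor-crystalline if and only if its restriction to $X'_C$ is.
\end{theorem}

The difficulty is that we have no control of the monodromy on the residue discs outside $X'_C$.
Even in rank two it can be all of $\mathrm{SL}_2(\Zp)$, or unbounded, so the usual successive approximations cannot start there.
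We work instead on a perfectoid toric tower.
The sections of the period sheaf attached to the local system form a closed subspace of the sections at the generic points.
At those points the desired module with connection is a spectral subspace for the Galois group of the tower.
On a suitable set of generators, the projection onto this subspace is a limit of polynomials in the group elements.
It therefore preserves the closed subspace, and this produces the module on all of $X$.

Once purity is known, only the groups $G_\eta$ matter.
They are pro-$p$, because $C$ is algebraically closed and the special fiber is reduced.
A pro-$p$ subgroup of $\mathrm{GL}_r(\Qp)$ lies within $p^{-1/r}$ of the identity for a suitable norm.
This is close enough when $p>2r+1$.

In arbitrary rank one has to pass to a covering, as in the monodromy theorem.

\begin{corollary}\label{cor:potential}
Let $\LL$ be a $\Qp$-local system of any rank on a smooth rigid space $Z$ over $C$.
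Then $Z$ has an \'etale covering by generic fibers of semistable formal schemes on which $\LL$ is twistor-crystalline.
If $Z$ is a connected proper curve and $\LL$ has a lattice, one finite Galois covering suffices.
\end{corollary}

We next extend the detection and recovery theorem of \cite{LY} beyond the arithmetic case.
Let $X_0$ be smooth and projective over $W(k)$, with $k$ finite and with geometrically connected fibers, and let $X$ be its completed base change to $\cO_C$.
Let $y\neq\infty$ be a classical point of $Y_I$, with residue field $C_y$.
If $V$ is a twistor-crystalline representation of $\pi_1^{\text{\'et}}(X_C)$, specialization at $y$ gives an algebraic flat bundle $E_y(V)$ on $X_0\otimes C_y$.

\begin{theorem}[Detection and recovery]\label{thm:detection}
Let $V,V_1,V_2$ be continuous $\Qp$-representations of $\pi_1^{\text{\rm\'et}}(X_C)$ which are twistor-crystalline, for example of dimension less than $(p-1)/2$.
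Fix $y$ as above.
\begin{enumerate}
\item If $V$ is absolutely irreducible, then $E_y(V)$ is irreducible.
\item If $E_y(V_1)\simeq E_y(V_2)$, then $V_1\simeq V_2$.
\end{enumerate}
\end{theorem}

Earlier crystalline descriptions concern special local systems.
Periodic Higgs--de Rham flows \cite{LSZ} describe crystalline ones, and Olsson's non-abelian comparison \cite{Ols} treats completions of the fundamental group along crystalline ones.
Morrow and Tsuji \cite{MT} treat generalized representations that are trivial modulo $[\epsilon]-1$.
The correspondences closest to ours assume that the local system is \emph{small}.
This condition goes back to Faltings \cite{Fal05}; see \cite{AGT,SW} for Higgs bundles and \cite{LMNQW} for $B_{\mathrm{dR}}^+$-coefficients.
Most recently, Chen, Liu, Wang, Yu and Zhu \cite{CLWYZ} have related small local systems over Robba rings to small connections, on formal schemes lifted to $A_{\inf}$.
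For stack-theoretic approaches we refer to \cite{ALRS,Bha}.

The local dictionary of Section~\ref{sec:realizations} is a variant of these small correspondences, and we claim no novelty for it.
Corollary~\ref{cor:potential} is also close to what they provide.
The new points are Theorem~\ref{thm:purity} and the resulting classification in Theorem~\ref{thm:main}, which puts no condition on the local system beyond its rank.
Theorem~\ref{thm:purity} is a geometric counterpart of the purity theorems of Tsuji and Moon for arithmetic local systems \cite{Tsu,Moon}.
The proof of Theorem~\ref{thm:detection}(1) adapts the determinant argument of \cite{LY}.

Section~\ref{sec:twistor} defines twistor $F$-isocrystals.
Section~\ref{sec:realizations} describes them in coordinates and constructs $\mathbb V$.
Section~\ref{sec:purity} proves Theorem~\ref{thm:purity}.
Section~\ref{sec:comparison} treats the generic points and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:potential}.
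Section~\ref{sec:detection} proves Theorem~\ref{thm:detection}.

\section{Twistor \texorpdfstring{$F$}{F}-isocrystals}\label{sec:twistor}

\subsection{Period rings}
Normalize absolute values by $|p|=|p^\flat|=p^{-1}$, and put $\omega=p^{-1/(p-1)}$.
Let $A=W(\cO_C^\flat)$ and $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$, and set
\[
q=[\epsilon],\qquad \mu=q-1,\qquad \nu=q^{1/p}-1,\qquad \xi=\mu/\nu .
\]
The element $\xi$ generates the kernel of $A\to\cO_C$ and is a unit multiple of $p-[p^\flat]$.

Let $J\subset(0,\infty)$ be a compact interval with rational endpoints, and let $\Spa(S,S^+)$ be affinoid perfectoid over $C$.
We write $\BB_J(S)$ for the completion of $W(S^{\flat+})[1/p[p^\flat]]$ for the norm
\begin{equation}\label{eq:norm}
\Bigl|\sum_n[a_n]p^n\Bigr|=\sup_{s\in J}\,\sup_n\,|a_n|^sp^{-n},
\end{equation}
where $|a_n|$ is the spectral norm.
Put $A_J=\BB_J(C)$.
We fix
\[
s_0=\frac1{p-2},\qquad I=[s_0,ps_0],\qquad I_0=\{s_0\},\qquad I_1=\{ps_0\},\qquad Y_I=\Spa A_I .
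\]
Note that $1<ps_0<2$.
Frobenius is an isometric isomorphism $\varphi:\BB_{I_1}\to\BB_{I_0}$.

A \emph{coefficient ring} is one of the rings $\Lambda=A_I,A_{I_0},A_{I_1}$, or the residue field $C_y$ at a classical point of $Y_I$.
Its unit ball is denoted by $\Lambda^+$.
For an $A$-algebra $B$, let $B_\Lambda^+$ be the $p$-adic completion of $(B\otimes_A\Lambda^+)/(p^\infty\text{-torsion})$, and put $B_\Lambda=B_\Lambda^+[1/p]$.
We write $B_J$ when $\Lambda=A_J$.
Then $W(S^{\flat+})_J=\BB_J(S)$.
Norms of scalars always refer to $A_I$, and elements of $A$ have norm at most $1$.

\begin{lemma}\label{lem:constants}
The following statements hold.
\begin{enumerate}
\item $|\xi|=p^{-s_0}<\omega$. In $A_{I_0}^+$, the element $\xi^p$ is divisible by $p$, and $\varphi(\xi)/p$ is a unit.
\item $\nu$ is a unit of $A_I$, and $|\nu^{-1}|=p^{ps_0/(p-1)}=p^{2/(p-2)}\omega$.
\item The element $\tau=\xi^{-1}\log q$ lies in $A_I$ and satisfies $|\tau/\nu-1|<1$.
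\item For $c\in\Z[1/p]\setminus\Z$, the ideal $(q^c-1)A$ contains $\nu$ and depends only on $v_p(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{eq:norm} to $p-[p^\flat]$ and $p-[p^\flat]^p$.
For (2), put $z=\epsilon^{1/p}-1$, so that $|z|=\omega$.
Then $\nu\equiv[z]$ modulo $pA$, and $|p/[z]|<1$.
For (3), we have $\tau/\nu=\mu^{-1}\log(1+\mu)$ and $|\mu|\leq|\xi|<\omega$.
For (4), the binomial series shows that $q^c-1$ divides $q^{c'}-1$ whenever $c'/c\in\Zp$.
\end{proof}

\subsection{Enlargements and crystals}
A \emph{chart} is an affine open $U=\Spf R\subset X$ with an \'etale map to \eqref{eq:chart}.
An affine open of a chart is again a chart.
We give $X$ the log structure $\cO_X\cap\cO_X[1/p]^\times$.
On a chart it is associated with $\mathbb N^{m+1}\sqcup_{\mathbb N}(\cO_C\setminus0)$; see \cite[\S1.6]{CK}.
We give $\Spf A$ the log structure associated with the Teichm\"uller map $\cO_C^\flat\setminus0\to A$.

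An \emph{enlargement} of $X$ consists of
\begin{itemize}
\item a $(p,\xi)$-adically complete, $\xi$-torsion-free $A$-algebra $B$ such that $B/\xi$ has bounded $p^\infty$-torsion;
\item an integral log structure on $\Spf B$ over that of $\Spf A$;
\item a strict morphism $\Spf(B/\xi)\to X$ of log formal schemes over $\cO_C$ which factors through some chart.
\end{itemize}
Morphisms respect all these data and are written in the direction of the rings.
The definition is modelled on Ogus's enlargements \cite{Ogu} and on Tsuji's Higgs site \cite[Chapter~IV]{AGT}.
If $X$ is smooth, the log structures may be ignored.

Given a chart, choose $\pi^\flat$ with $(\pi^\flat)^\sharp=\pi$.
Let $\cR$ be the $(p,\xi)$-completely \'etale lift of $R$ over
\[
A\langle T_0,\dots,T_m,T_{m+1}^{\pm1},\dots,T_d^{\pm1}\rangle/(T_0\cdots T_m-[\pi^\flat]).
\]
With the log structure given by $T_0,\dots,T_m$, it is an enlargement.
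Let $D_1,\dots,D_d$ be its derivations dual to $d\log T_1,\dots,d\log T_d$.

\begin{lemma}\label{lem:lifting}
Every enlargement $B$ of the chart $U$ receives a morphism $h:\cR\to B$.
The morphisms $\cR\to B$ are parametrized by $x\in B^d$, through $T_i\mapsto h(T_i)(1+\xi x_i)$ for $1\leq i\leq d$.
In particular, the coproduct of $\cR$ with itself is $\cR\langle x_1,\dots,x_d\rangle$.
\end{lemma}

\begin{proof}
By integrality, the lifts of $T_i$ to the log structure of $\Spf B$ form a torsor under $1+\xi\cO$.
This sheaf has a complete filtration with graded pieces $\cO/\xi$, so the torsor is trivial on the affine $\Spf B$.
Choose lifts of $T_1,\dots,T_d$.
There is a unique lift of $T_0$ for which the product of the lifts of $T_0,\dots,T_m$ is $\pi^\flat$.
The resulting map extends uniquely to $\cR$ by \'etaleness.
Since $B$ is $\xi$-torsion-free, the choices are parametrized by $B^d$.
\end{proof}

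A \emph{crystal over $\Lambda$} assigns to every enlargement $B$ a finite projective $B_\Lambda$-module $\cM(B)$, with transitive isomorphisms $\cM(B_1)\otimes(B_2)_\Lambda\simeq\cM(B_2)$ for all morphisms $B_1\to B_2$.
A crystal $\cM$ over $A_I$ has base changes $\cM_{I_0}$, $\cM_{I_1}$ and $\cM_y$.

\subsection{Frobenius structures}
Let $B$ be an enlargement, with log structure $\alpha:N\to\cO$.
Let $B'$ be the ring $B_{I_0}^+$, regarded as an $A$-algebra through $\varphi:A\to A$.
Give it the log structure associated with $n\mapsto\alpha(n)^p$.
By Lemma~\ref{lem:constants}(1), $\xi$ acts on $B'$ as $p$ times a unit, and $b\mapsto b^p$ defines an $A$-algebra map $B/\xi\to B'/p$.
This makes $B'$ an enlargement, functorially in $B$.
The map $\varphi:A_{I_1}\to A_{I_0}$ induces a map $B'_{I_1}\to B_{I_0}$.
For a crystal $\cM$ over $A_{I_1}$, we define a crystal over $A_{I_0}$ by
\[
(F^*\cM)(B)=\cM(B')\otimes_{B'_{I_1}}B_{I_0}.
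\]
If $B$ has a lift $\phi$ of the logarithmic Frobenius over $\varphi$, then $\phi$ induces a morphism of enlargements $B\to B'$.
In that case
\begin{equation}\label{eq:frob}
(F^*\cM)(B)=\phi^*\cM(B).
\end{equation}

A \emph{twistor $F$-isocrystal} on $X$ is a crystal $\cM$ over $A_I$ with an isomorphism $F^*\cM_{I_1}\simeq\cM_{I_0}$.

\section{Local descriptions and period realizations}\label{sec:realizations}

\subsection{Connections and small modules}
Fix a chart $U$ and a coefficient ring $\Lambda$, and put $P=\cR_\Lambda$.
All the $T_i$ are units of $P$.
The group $\Gamma=\Zp^d$ acts on the enlargement $\cR$.
Its $i$-th generator $\gamma_i$ multiplies $T_i$ by $q$ and fixes the other $T_j$ with $j\geq1$.
On any $\Lambda$-module with a $\Gamma$-action we put
\[
\delta_i=\nu^{-1}(\gamma_i-1),\qquad \delta_{i,n}=\nu^{-1}(\gamma_i^{p^n}-1).
\]
Finite projective modules carry their natural Banach topology, and $\rho$ denotes the spectral radius of a bounded operator.
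A finite projective $P$-module with a continuous semilinear $\Gamma$-action is \emph{small} if $\rho(\delta_i)<\omega$ for all $i$.

\begin{lemma}\label{lem:local}
Evaluation on $\cR$ identifies the following categories:
\begin{enumerate}
\item crystals over $\Lambda$ on $U$;
\item finite projective $P$-modules with commuting $\Lambda$-linear operators $\theta_1,\dots,\theta_d$ such that $\theta_i(fv)=\xi D_i(f)v+f\theta_i(v)$ and $\rho(\theta_i)<\omega$;
\item small modules over $P$.
\end{enumerate}
The last two structures are related by $\gamma_i=\exp(\tau\theta_i)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lifting}, a crystal is a finite projective $P$-module $M$ with a descent datum over $P\langle x\rangle$.
Put $u_i=\xi^{-1}\log(1+\xi x_i)$, read as a power series in $x_i$.
Since $|\xi|<\omega$, we have $P\langle x\rangle=P\langle u\rangle$.
In these coordinates the second projection is $\exp(\sum u_i\xi D_i)$, and composition is addition of the $u_i$.
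The cocycle condition therefore says that the descent datum is
\begin{equation}\label{eq:taylor}
v\longmapsto\sum_{k\in\mathbb N^d}\frac{\theta^k(v)}{k!}u^k
\end{equation}
for commuting operators $\theta_i$ satisfying the Leibniz rule.
The series converges if $\rho(\theta_i)<\omega$ for all $i$.
Conversely, suppose that it converges on a finite set of generators.
By the Leibniz rule, $\theta_i^k/k!$ then tends to zero in operator norm.
For $k=p^n$ we have $|k!|=\omega^{k-1}$, so $|\theta_i^k|<\omega^k$ for large $n$.
Hence $\rho(\theta_i)<\omega$.
This identifies (1) with (2).

The automorphism $\gamma_i$ corresponds to $u_i=\tau$ and $u_j=0$ for $j\neq i$.
It therefore acts on $M$ by $\exp(\tau\theta_i)$.
By Lemma~\ref{lem:constants}(3), $\delta_i$ is $\theta_i$ times a commuting operator of the form $1+N$ with $\rho(N)<1$.
Thus $\rho(\delta_i)=\rho(\theta_i)$.
Conversely, for a small module put $\theta_i=\tau^{-1}\log\gamma_i$.
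The spectral radii again agree, and the Leibniz rule follows by differentiating the semilinearity of $\gamma_i^a$ at $a=0$.
\end{proof}

If $X$ comes from a smooth $X_0$ over $W(k)$, the rings $\cR$ are the coordinate rings of affine opens of $X_0\widehat\otimes A$.
The first-order part of \eqref{eq:taylor} gives a connection $\nabla=\xi^{-1}\sum\theta_i\,d\log T_i$, independent of the coordinates.
Together with \eqref{eq:frob}, this recovers the description in the Introduction.

\subsection{The toric tower}\label{subsec:tower}
In this subsection $\Lambda=A_J$.
Let $U_\infty=\Spa(R_\infty[1/p],R_\infty)$ be the perfectoid $\Gamma$-torsor over $U_C$ obtained by adjoining $p$-power roots of the $T_i$.
The rule $T_i\mapsto[T_i^\flat]$ gives an equivariant map $\cR\to W(R_\infty^\flat)$; see \cite[\S3]{CK}.
Put
\[
\tP=\BB_J(U_\infty),\qquad \Xi=(\Z[1/p]\cap[0,1))^d,\qquad \Xi_n=\{\chi\in\Xi:p^n\chi\in\Z^d\},
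\]
and write $T^\chi=T_1^{\chi_1}\cdots T_d^{\chi_d}$.

For a generic point $\eta$ of the special fiber of $U$, the ring $\cO_{F_\eta}$ is a completed filtered colimit of \'etale $R$-algebras.
The same constructions give rings $P_\eta\subset\tP_\eta$, and we define small modules over $P_\eta$ as before.
At $\eta$, all but one of $T_0,\dots,T_d$ are units, and their residues form a $p$-basis.
So the tower over $F_\eta$ is a perfectoid field $F_{\eta,\infty}$, the completion of a Galois extension with group $\Gamma$.

\begin{lemma}\label{lem:tower}
The following statements hold.
\begin{enumerate}
\item There is an orthogonal decomposition $\tP=\widehat\bigoplus_{\chi\in\Xi}PT^\chi$.
On $PT^\chi$ the operator $\nu^{-1}(\gamma_i-q^{\chi_i})$ has norm at most $|\xi|$.
The same is true for $\tP_\eta$.
\item The map $\tP\to\prod_\eta\tP_\eta$ is an isometric embedding.
\end{enumerate}
\end{lemma}

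\begin{proof}
Use $T_0\cdots T_m=[\pi^\flat]$ to assign to each monomial an exponent in $\Z[1/p]^d$.
Grouping monomials by their exponent modulo $\Z^d$ gives a completed direct sum of $\cR$-modules
\[
W(R_\infty^\flat)=\widehat\bigoplus_{\chi\in\Xi}\cR^{(\chi)},
\]
and $\cR^{(\chi)}$ becomes $PT^\chi$ over $\Lambda$.
On $\cR$ we have $\gamma_i\equiv1$ modulo $\mu$, by \'etaleness.
Hence $\gamma_i\equiv q^{\chi_i}$ modulo $\mu$ on $\cR^{(\chi)}$.

Every $A$-linear endomorphism of $W(R_\infty^\flat)$ has norm at most $1$.
Indeed, $R_\infty^\flat$ is the ring of power-bounded elements, so each term $[a_n]p^n$ can be written as $[c_n]p^n[a_n']$ with $a_n'\in R_\infty^\flat$, $c_n\in\cO_C^\flat$ and $|c_n|$ arbitrarily close to $|a_n|$.
Applying this to the projections and to the operator $\bigoplus_\chi\mu^{-1}(\gamma_i-q^{\chi_i})$ proves (1).

Each finite level of the tower has a semistable model.
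Its spectral norm is the maximum of the norms at the generic points of the special fiber, and exactly one such point lies above each $\eta$.
Thus $R_\infty[1/p]\to\prod_\eta F_{\eta,\infty}$ is isometric.
So is its tilt, and (2) follows from \eqref{eq:norm}.
\end{proof}

An element $v$ of a Banach $\Lambda$-module with a $\Gamma$-action has \emph{level $n$} if $\delta_{i,n}^kv\to0$ as $k\to\infty$, for every $i$.

\begin{lemma}\label{lem:level}
Let $M$ be a small module over $P$, and put $\tM=M\otimes_P\tP=\widehat\bigoplus_\chi MT^\chi$.
Every element of level $n$ lies in $\bigoplus_{\chi\in\Xi_n}MT^\chi$.
In particular, $M$ is the set of elements of level $0$ in $\tM$.
The same holds over $P_\eta$.
\end{lemma}

\begin{proof}
The components of an element of level $n$ have level $n$.
Suppose that $c=p^n\chi_i$ is not an integer.
Under $MT^\chi\simeq M$, the operator $\delta_{i,n}$ becomes
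\[
\frac{q^c-1}{\nu}\Bigl(1+\frac{q^c\nu}{q^c-1}\,\delta_{i,n}\Bigr).
\]
Here $\nu/(q^c-1)\in A$, and $\delta_{i,n}$ is topologically nilpotent on $M$.
So this operator has a power-bounded inverse, and $MT^\chi$ has no nonzero element of level $n$.
\end{proof}

\subsection{Period realization}
Let $\Spa(S,S^+)\to X_C$ be an affinoid perfectoid that lifts to $U_\infty$ for some chart.
Such objects form a covering sieve for the $v$-topology.
Let $N$ be the pullback of the log structure of $X$ to $\Spf S^+$.
Give $W(S^{\flat+})$ the log structure associated with
\[
N\times_{\cO}\cO^\flat\longrightarrow W(\cO^\flat),\qquad(n,a)\longmapsto[a],
\]
where the fiber product of sheaves is formed using $\sharp:\cO^\flat\to\cO$.
For any lift to $U_\infty$, this is the pullback of the log structure of $\cR$.
Thus $W(S^{\flat+})$ is an enlargement with a Frobenius lift, functorially in $S$.
For a crystal $\cM$ we put
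\[
\BB(\cM)(S)=\cM\bigl(W(S^{\flat+})\bigr).
\]

We use two results of Kedlaya--Liu \cite[Theorems~2.7.7 and~8.5.12]{KL}, in the form given in \cite[Proposition~II.2.1 and Corollary~II.2.20]{FS}.
First, finite projective $\BB_J$-modules satisfy $v$-descent on affinoid perfectoids.
We call the resulting sheaves \emph{$\BB_J$-bundles}.
On $U_C$ they are the same as finite projective $\tP$-modules with a continuous semilinear $\Gamma$-action.
Second, a $\BB_I$-bundle $\mathbb M$ with an isomorphism $\varphi^*\mathbb M_{I_1}\simeq\mathbb M_{I_0}$ is a family of vector bundles on the Fargues--Fontaine curve.
The functor $\LL\mapsto\LL\otimes\BB_I$ is an equivalence from $\Qp$-local systems to those families that are semistable of slope zero at all geometric points.

By \eqref{eq:frob}, a twistor $F$-isocrystal $\cM$ gives such a family $\BB(\cM)$.
It is \emph{admissible} if the family is pointwise semistable of slope zero, and $\mathbb V(\cM)$ is then the corresponding local system.

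\begin{proposition}\label{prop:ff}
The functor $\mathbb V$ is fully faithful.
A local system $\LL$ is twistor-crystalline if and only if, for every chart $U$, the $\Gamma$-module $(\LL\otimes\BB_I)(U_\infty)$ is the base change of a small module over $P=\cR_I$.
\end{proposition}

\begin{proof}
On a chart, $\BB$ is the functor $M\mapsto M\otimes_P\tP$ on small modules.
An equivariant $\tP$-linear map preserves elements of level $0$.
So $\BB$ is fully faithful on crystals over each $A_J$, by Lemma~\ref{lem:level}.
The cases $J=I$ and $J=I_0$ give the full faithfulness of $\mathbb V$.

The stated condition is clearly necessary.
If it holds, Lemma~\ref{lem:local} gives on every chart a crystal realizing $\LL\otimes\BB_I$.
By full faithfulness these crystals agree canonically on intersections, which are again charts.
Since every enlargement factors through a chart, they define a crystal $\cM$ on $X$.
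The crystals $F^*\cM_{I_1}$ and $\cM_{I_0}$ both realize $\LL\otimes\BB_{I_0}$.
Full faithfulness over $A_{I_0}$ supplies the Frobenius structure.
\end{proof}

\begin{remark}[Constant objects]
Let $X_0$ be smooth over $W(k)$, and let $(E,\nabla,\varphi,\Fil^\bullet)$ be a filtered $F$-isocrystal on it.
The Rees module $\sum_j\xi^{-j}\Fil^jE\,\widehat\otimes A_I$ is stable under $\xi\nabla$ by Griffiths transversality, and $\rho(\theta_i)\leq|\xi|$ by convergence.
On the boundary circles $\xi$ is invertible, so $\varphi$ makes this module a twistor $F$-isocrystal.
The ring $A_{\mathrm{crys}}$ maps to $A_I$, where $\log q$ is $\xi$ times a unit.
Hence, if $E$ is associated with a crystalline local system, the filtered crystalline comparison identifies the realization of the Rees module with the pullback of that local system to $X_C$.
\end{remark}

\section{Purity}\label{sec:purity}

In this section and the next, $\Lambda=A_I$.
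We first show that every $\Gamma$-module over $\tP$ has generators of finite level.
We then use the generic points to split these generators into elements of level $0$.

\subsection{Spectral projections}
The following is the usual graph transform for a hyperbolic operator.

\begin{lemma}\label{lem:hyperbolic}
Let $W=W_0\oplus W_1$ be an orthogonal sum of Banach spaces over $\Qp$, with projection $e^0$ onto $W_0$, and let $0<\varepsilon\leq c<1$.
Let $\delta^0$ be a bounded operator preserving both summands.
Assume that it has norm at most $c$ on $W_0$, and an inverse of norm at most $1$ on $W_1$.
If $|\delta-\delta^0|\leq\varepsilon$, then there is an idempotent $e$ such that
\[
|e-e^0|\leq\varepsilon,\qquad|\delta e|\leq c,\qquad eW=\{w:\delta^kw\to0\}.
\]
Moreover, $e$ commutes with every bounded operator that commutes with $\delta$.
\end{lemma}

\begin{proof}
Write $\delta=\left(\begin{smallmatrix}a&b\\b'&a'\end{smallmatrix}\right)$.
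Then $|a|\leq c$, $|b|,|b'|\leq\varepsilon$ and $|a'^{-1}|\leq1$.
The equations
\[
G=a'^{-1}\bigl(G(a+bG)-b'\bigr),\qquad H=(aH+b-Hb'H)a'^{-1}
\]
for $G:W_0\to W_1$ and $H:W_1\to W_0$ define contractions of the balls of radius $\varepsilon$.
Let $G,H$ be their solutions.
Then $Q=\left(\begin{smallmatrix}1&H\\G&1\end{smallmatrix}\right)$ is an isometry with $|Q-1|\leq\varepsilon$, and
\[
Q^{-1}\delta Q=\operatorname{diag}(a+bG,\ a'+b'H).
\]
The first block has norm at most $c$, and the second has an inverse of norm at most $1$.
So $e=Qe^0Q^{-1}$ has the three stated properties.
Its kernel consists of the $w$ that admit a bounded sequence $w=w_0,w_1,\dots$ with $\delta w_{k+1}=w_k$.
Thus any bounded operator commuting with $\delta$ preserves the image and the kernel of $e$.
\end{proof}

The next lemma is a form of Sen's decompletion; compare \cite[\S3]{BC}.

\begin{lemma}\label{lem:generators}
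Let $\tM$ be a finite projective $\tP$-module with a continuous semilinear $\Gamma$-action.
For some $n$, it is generated by finitely many elements of level $n$.
\end{lemma}

\begin{proof}
The closed subrings $P_n=\bigoplus_{\chi\in\Xi_n}PT^\chi$ have dense union.
So every idempotent matrix over $\tP$ is conjugate to one over some $P_{n_0}$.
We may therefore write $\tM=\Pi\tP^N\subset\tP^N$ with $\Pi$ an idempotent over $P_{n_0}$, and use the induced norm.
If $b_1,\dots,b_N$ are the columns of $\Pi$, every $v\in\tM$ with coordinates $v_j$ satisfies $v=\sum v_jb_j$.

For $n\geq n_0$, let $\sigma_{i,n}$ act on $PT^\chi$ by $q^c$, where $c=p^{n-n_0}\{p^{n_0}\chi_i\}$ and the braces denote the fractional part.
This operator is $P_{n_0}$-linear, so it acts on $\tM$ coordinatewise.
By Lemma~\ref{lem:tower}(1), the operators $(q^{-\chi_i}\gamma_i)^{p^n}$ tend to $1$ on $PT^\chi$, uniformly in $\chi$.
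Also $p^n\chi_i-c\in p^{n-n_0}\Z$.
Hence $|\gamma_i^{p^n}-\sigma_{i,n}|\to0$ on $\tP$.
Since $\gamma_i^{p^n}b_j\to b_j$, the same holds on $\tM$.

Split $\tM=W_0\oplus W_1$ according to whether $p^n\chi_i$ is an integer or not.
This splitting is $P_{n_0}$-linear and orthogonal, and $b_j\in W_0$.
The operator $\nu^{-1}(\sigma_{i,n}-1)$ has norm at most $|\xi|$ on $W_0$.
On $W_1$ it has an inverse of norm at most $1$, by Lemma~\ref{lem:constants}(4).

Fix $\varepsilon\leq|\xi|$ with $\varepsilon\max|b_j|<1$.
For large $n$, Lemma~\ref{lem:hyperbolic} applies to every $\delta_{i,n}$ and gives commuting idempotents $e_i$.
Put $e=e_1\cdots e_d$.
The elements $eb_j$ have level $n$, and $|eb_j-b_j|\leq\varepsilon|b_j|$.
The $\tP$-linear map $v\mapsto\sum v_j\,eb_j$ is at distance less than $1$ from the identity.
It is therefore surjective.
\end{proof}

\subsection{Proof of the purity theorem}

\begin{proposition}[Descent from the generic points]\label{prop:purity}
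Let $\tM$ be a finite projective $\tP$-module with a continuous semilinear $\Gamma$-action.
Suppose that, for each generic point $\eta$ of the special fiber of $U$, the module $\tM\otimes\tP_\eta$ is the base change of a small module $M_\eta$ over $P_\eta$.
Then $\tM$ is the base change of a small module over $P$.
\end{proposition}

\begin{proof}
Put
\[
D=\prod_\eta M_\eta,\qquad W=\prod_\eta\tM\otimes\tP_\eta=\widehat\bigoplus_{\chi\in\Xi}DT^\chi .
\]
By Lemma~\ref{lem:tower}(2) and projectivity, $\tM$ is a closed subspace of $W$.
Set $M=\tM\cap D$.
It is a closed $\Gamma$-stable $P$-submodule.

We first show that $M$ generates $\tM$.
By Lemmas~\ref{lem:generators} and~\ref{lem:level}, there is an $n$ such that $\tM$ is generated by finitely many elements of
\[
\tM_n:=\tM\cap\bigoplus_{\chi\in\Xi_n}DT^\chi .
\]
Consider the polynomials
\[
E_i=\prod_c\frac{\gamma_i-q^c}{1-q^c}\in A_I[\gamma_i],
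\qquad c\in\Bigl\{\frac1{p^n},\dots,\frac{p^n-1}{p^n}\Bigr\}.
\]
Let $\chi\in\Xi_n$ and identify $DT^\chi$ with $D$.
Then $\gamma_i$ acts as $q^{\chi_i}(1+\nu\delta)$, where $\delta=\delta_i|_D$ is topologically nilpotent.
For $c\neq\chi_i$, Lemma~\ref{lem:constants}(4) gives
\[
\gamma_i-q^c\in(q^{\chi_i}-q^c)(1+A\delta).
\]
If $\chi_i=0$, it follows that $E_i\in1+\delta A[\delta]$.
If $\chi_i\neq0$, the remaining factor is $\gamma_i-q^{\chi_i}=q^{\chi_i}\nu\delta$.
As $c$ runs over the other values, $c-\chi_i$ runs over the nonzero classes in $p^{-n}\Z/\Z$ other than $-\chi_i$.
By Lemma~\ref{lem:constants}(4) again,
\[
\nu\,\frac{\prod_{c\neq\chi_i}(q^{\chi_i}-q^c)}{\prod_c(1-q^c)}\in\frac{\nu}{q^{\chi_i}-1}A^\times\subset A .
\]
So $E_i\in\delta A[\delta]$ in this case.

Consequently $(E_1\cdots E_d)^{p^k}$ tends to the identity on $D$, and to zero on $DT^\chi$ for $0\neq\chi\in\Xi_n$.
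These operators preserve the closed subspace $\tM$.
Hence, for $v=\sum v_\chi T^\chi\in\tM_n$ with $v_\chi\in D$, we have $v_0\in M$.
Applying this to $T^{-\chi}v\in\tM_n$ gives $v_\chi\in M$ for every $\chi$.
Thus $\tM$ is generated by finitely many elements of $M$.

These elements define a surjection $f:\tP^N\to\tM$, and the composite $\tP^N\to W$ respects the gradings by $\Xi$.
Taking components of degree $0$ shows that $f(P^N)=M$.
If $g$ is a $\tP$-linear section of $f$, the degree $0$ component of $g|_M$ is a $P$-linear section of $P^N\to M$.
So $M$ is finite projective.
The map $M\otimes_P\tP\to\tM$ is surjective, and it is injective because it is injective on each graded piece.
Finally, $M$ is a closed stable subspace of $D$, so $\rho(\delta_i)<\omega$ on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
One direction is restriction.
Suppose that $\LL|_{X'_C}$ is twistor-crystalline, and let $U$ be a chart of $X$.
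Each generic point $\eta$ of $U$ has an affine neighborhood in $U\cap X'$, which we equip with the same coordinates.
There $\LL\otimes\BB_I$ comes from a small module.
Its base change to $P_\eta$ is small, because
\begin{equation}\label{eq:leibniz}
\delta_i^k(fv)=\sum_{j=0}^k\binom kj\,\gamma_i^j\delta_i^{k-j}(f)\,\delta_i^j(v)
\end{equation}
and $|\delta_i|\leq|\xi|$ on $P_\eta$.
Now apply Propositions~\ref{prop:purity} and~\ref{prop:ff}.
\end{proof}

\section{Stable norms and crystalline comparison}\label{sec:comparison}

Fix a chart and a generic point $\eta$.
Let $\overline F$ be a completed algebraic closure of $F_\eta$ containing $F_{\eta,\infty}$, and let $H$ be the kernel of $G_\eta\to\Gamma$.
For a continuous $\Qp$-representation $V$ of $G_\eta$, put
\[
\tM(V)=\bigl(V\otimes_{\Qp}\BB_I(\overline F)\bigr)^H .
\]
If $V$ is the stalk of a local system $\LL$, this is $(\LL\otimes\BB_I)(U_\infty)\otimes\tP_\eta$.

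\begin{proposition}\label{prop:generic}
Suppose that $V$ has a norm such that $|g-1|\leq p^{-a}$ for all $g\in G_\eta$, with $a>2/(p-2)$.
Then $\tM(V)$ is the base change of a small module over $P_\eta$.
\end{proposition}

\begin{proof}
Choose an orthogonal basis $(v_j)$ of $V$.
Give $V\otimes\BB_I(\overline F)$ the norm $|\sum f_jv_j|=\max|f_j||v_j|$, and give $\End(V)\otimes\BB_I(\overline F)$ the operator norm.
We let $G_\eta$ act on the latter ring through its second factor.
By Lemma~\ref{lem:constants}, we can fix $\lambda>1$ such that
\[
c:=\max\bigl(|\xi|,\ \lambda p^{-a}|\nu^{-1}|\bigr)<\omega .
\]

We first descend through $H$ by the Tate--Sen method \cite[\S3.2]{BC}, keeping track of norms.
Let $H'\subset H$ be an open normal subgroup.
The corresponding extension of $F_{\eta,\infty}^\flat$ is separable and perfect.
After extracting $p$-power roots, it contains elements $\beta$ of trace $1$ with $|\beta|$ arbitrarily close to $1$.
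The element $\operatorname{Tr}[\beta]-1$ is divisible by $p$, and its Teichm\"uller coefficients have norm at most $|\beta|$.
So for suitable $\beta$, the element $\alpha=[\beta]/\operatorname{Tr}[\beta]$ is $H'$-invariant, has trace $1$, and satisfies $|\alpha|\leq\lambda$.

Let $h\mapsto U_h$ be a continuous cocycle on $H$ with values in the units of $\End(V)\otimes\BB_I(\overline F)$, such that $|U_h-1|\leq b\leq p^{-a}$.
Choose $H'$ on which $|U_h-1|\leq b/(2\lambda)$, and put $Q_1=\sum_tt(\alpha)U_t$, where $t$ runs over representatives of $H/H'$.
Then $|Q_1-1|\leq\lambda b<1$, and the cocycle relation gives
\[
|Q_1^{-1}U_hh(Q_1)-1|\leq b/2\qquad(h\in H).
\]
Start with the cocycle given by the action of $H$ on $V$, and iterate.
The product of the resulting matrices converges to a matrix $Q$ with $|Q-1|\leq\lambda p^{-a}$ such that $Qv$ is $H$-invariant for all $v\in V$.
Thus $Q$ identifies $W=V\otimes\tP_\eta$ with $\tM(V)$.
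Under this identification $\gamma_i$ acts as $U_i\circ(1\otimes\gamma_i)$, with $|U_i-1|\leq\lambda p^{-a}$.

We next descend through $\Gamma$.
Let $\delta_i^0$ act on $V\otimes P_\eta T^\chi$ by $\nu^{-1}(q^{\chi_i}-1)$.
It vanishes if $\chi_i=0$, and otherwise has an inverse of norm at most $1$.
Lemma~\ref{lem:tower}(1) gives $|\delta_i-\delta_i^0|\leq c$.
Apply Lemma~\ref{lem:hyperbolic} with $\varepsilon=c$, and let $e$ be the product of the resulting commuting idempotents.
Then $D=eW$ is the space of elements of level $0$, and $|\delta_i|\leq c$ on $D$.
Also $|e-e^0|\leq c$, where $e^0$ is the projection onto $V\otimes P_\eta$.
By \eqref{eq:leibniz}, $D$ is a $\Gamma$-stable $P_\eta$-submodule.

Let $\Psi$ be the $\tP_\eta$-linear endomorphism of $W$ sending $v_j$ to $ev_j$.
Since $|\Psi-1|\leq c$, it is an automorphism, and $e^0\Psi$ is an automorphism of $V\otimes P_\eta$.
Moreover, $\Psi(V\otimes P_\eta)\subset D$, and $e^0$ is injective on $D$ because $|e^0w-w|\leq c|w|$ there.
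It follows that $D=\Psi(V\otimes P_\eta)$.
Hence $D$ is free and small, and $D\otimes\tP_\eta=W$.
\end{proof}

The required norms come from the standard filtration of a pro-$p$ Iwahori subgroup, which goes back to Lazard \cite{Laz}.

\begin{lemma}[Stable norms]\label{lem:iwahori}
Let $L/\Qp$ be finite of ramification index $e$, and let $V$ be a continuous $L$-representation of $G_\eta$ of dimension $r$.
Then $V$ has a norm such that $|g-1|\leq p^{-1/(er)}$ for all $g\in G_\eta$.
\end{lemma}

\begin{proof}
Since the special fiber is reduced, $F_\eta$ has the same value group as $C$, and this group is divisible.
The field is complete and its residue field is separably closed.
So it has no nontrivial tame extension, and $G_\eta$ is pro-$p$.

Let $\varpi$ be a uniformizer of $L$ and $V_0$ a stable $\cO_L$-lattice.
The action on $V_0/\varpi V_0$ is unipotent.
Hence there is a decreasing chain of lattices $(V_j)_{j\in\Z}$ with $V_{j+r}=\varpi V_j$ and $(g-1)V_j\subset V_{j+1}$.
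Put $|v|=p^{-j/(er)}$ for $v\in V_j\setminus V_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Full faithfulness is part of Proposition~\ref{prop:ff}.
By Propositions~\ref{prop:ff} and~\ref{prop:purity}, it remains to verify the hypothesis of Proposition~\ref{prop:generic} at every $\eta$.

In case (1), we have $2er\leq p-3$, since $p$ is odd.
Thus $a=1/(er)>2/(p-2)$, and Lemma~\ref{lem:iwahori} applies.
In case (2), the norm defined by the lattice gives $a=1>2/(p-2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potential}]
\'Etale locally, $Z$ is affinoid and $\LL$ has a lattice that is trivial modulo $p$.
By Temkin's theorem \cite{Tem}, every quasi-compact smooth rigid space over $C$ has an \'etale covering that admits a strictly semistable formal model.
Now apply Theorem~\ref{thm:main}(2).
For a proper curve, take the Galois covering that trivializes the lattice modulo $p$, and use the semistable reduction theorem.
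\end{proof}

\begin{remark}[The bound on the rank is sharp]\label{rem:sharp}
Take $X=\Spf\cO_C\langle T^{\pm1}\rangle$ and $V=\Qp(\varpi)$, where $\varpi^{(p-1)/2}=p$.
Let the generator of $\Gamma$ act on $V$ by $1+\varpi$.
This defines a $\Qp$-local system of rank $(p-1)/2$, with $\tM=V\otimes\tP$.
On $V\otimes A_I$ the operator $\delta_1$ is multiplication by $\varpi/\nu$.
Its spectral radius is $p^{(ps_0-2)/(p-1)}$, which lies strictly between $\omega$ and $1$.
If $\tM$ came from a small module $M$, then Lemma~\ref{lem:level} would give $V\otimes A_I\subset M$.
This contradicts $\rho(\delta_1|_M)<\omega$.
So the local system is not twistor-crystalline.
The strict inequality already fails at the point $\infty$, where $|\varpi/\nu|=\omega$.
\end{remark}

\section{Detection and recovery}\label{sec:detection}

Let $X_0$ and $y$ be as in Theorem~\ref{thm:detection}.
The field $C_y$ is an untilt of $C^\flat$, so it is algebraically closed with residue field $\overline{\mathbb F}_p$.
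Write $\cO_{C_y}=A/\xi_y$, and define $v$-sheaves on $X_C$ by
\[
\cO_y^+=W(\cO^{\flat+})/\xi_y,\qquad\cO_y=\cO_y^+[1/p].
\]
The element $\xi$ is invertible in $C_y$.
By Lemma~\ref{lem:local} and rigid GAGA, crystals over $C_y$ form a full subcategory of the flat bundles on $X_0\otimes C_y$.
This subcategory is stable under horizontal subbundles, since spectral radii do not increase on closed stable subspaces.
If $V$ corresponds to $\cM$, then $E_y(V)$ is by definition $\cM_y$, and its realization $\BB(E_y(V))$ is $V\otimes\cO_y$.

Let $\tX$ be the limit of the pointed connected finite \'etale coverings of $X_C$.
The following is the analogue at $y$ of a computation of Heuer \cite[\S4]{Heu}.

\begin{lemma}\label{lem:cover}
We have $H^0(\tX,\cO_y)=C_y$, and $H^1(\tX,\cO_y^+)$ is killed by $p$.
\end{lemma}

\begin{proof}
Choose a pseudo-uniformizer $z\in\cO_C^\flat$ dividing both $p^\flat$ and $\xi_y\bmod p$.
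Then $\cO_y^+/[z]=\cO^{\flat+}/z=\cO^+/z^\sharp$.
Scholze's primitive comparison theorem \cite[Theorem~5.1 and its proof]{Sch} says that, for $Z$ smooth and proper over $C$, the map
\[
H^j(Z,\mathbb F_p)\otimes\cO_C^\flat/z\longrightarrow H^j(Z,\cO^{\flat+}/z)
\]
is an almost isomorphism.
Pass to the colimit over the coverings of $X_C$.
Since $H^0(\tX,\mathbb F_p)=\mathbb F_p$ and $H^1(\tX,\mathbb F_p)=0$, the group $H^0(\tX,\cO_y^+/[z])$ is almost $\cO_{C_y}/[z]$, and $H^1$ is almost zero.
By induction the same holds modulo $[z]^n$.
The lemma follows by taking the inverse limit.
\end{proof}

\begin{lemma}[Rank-one objects]\label{lem:rankone}
Let $\mathcal L$ be a crystal of rank one over $C_y$.
Then some positive tensor power of $\BB(\mathcal L)$ is trivial on $\tX$.
\end{lemma}

\begin{proof}
We may replace $\mathcal L$ by a positive power at any point.
Its underlying line bundle has a connection, so it is numerically trivial.
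The scheme $\Pic^\tau_{X_0/W(k)}$ is proper, so this line bundle extends to $X_0\otimes\cO_{C_y}$.
The ring $\cO_{C_y}/p$ is a filtered union of finite rings, and hence $\Pic^\tau(\cO_{C_y}/p)$ is a torsion group.
We may therefore assume that the extension is trivial modulo $p$.

Cover $X$ by finitely many charts, and lift a generator modulo $p$ to local generators $l_\alpha$.
Their ratios are congruent to $1$ modulo $p$.
Write $\theta_il_\alpha=f_{\alpha,i}l_\alpha$.
After taking a further $p$-power, we have $|f_{\alpha,i}|\leq p^{-1}$.
For a multi-index $k$ of total degree $n\geq1$, it follows that
\[
\bigl|\theta^k(l_\alpha)/(k!\,l_\alpha)\bigr|\leq p^{-1}(|\xi|/\omega)^{n-1}\leq p^{-1}.
\]
By \eqref{eq:taylor}, the pullback of $l_\alpha$ along a morphism $\cR\to W(S^{\flat+})$ is then independent of the morphism and of $\alpha$, up to a factor in $1+p\cO_y^+(S)$.
So $\BB(\mathcal L)$ comes from a torsor under $1+p\cO_y^+$.
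The logarithm identifies this group with $p\cO_y^+$.
By Lemma~\ref{lem:cover}, the $p$-th power of the torsor is trivial on $\tX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detection}]
\emph{Part \textup{(1)}.}
Let $N\subset E_y(V)$ be a horizontal subbundle of rank $n$, with $0<n<\dim V$.
On $\tX$, its realization $\BB(N)$ is locally a direct summand of the constant module $V\otimes\cO_y$.
By Lemma~\ref{lem:rankone}, for some $l\geq1$ the line
\[
\BB(\det N)^{\otimes l}\subset\Bigl(\bigwedge\nolimits^nV\Bigr)^{\otimes l}\otimes\cO_y
\]
is generated by a global section on $\tX$.
This section is a constant vector, by Lemma~\ref{lem:cover}.
The Pl\"ucker embedding followed by the $l$-th Veronese embedding is a closed immersion.
Hence $\BB(N)=V'\otimes_{C_y}\cO_y$ for a subspace $V'\subset V\otimes C_y$ of dimension $n$.
Since $\BB(N)$ is defined on $X_C$, the subspace $V'$ is stable under the fundamental group.
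So $V$ is not absolutely irreducible.

\smallskip
\noindent\emph{Part \textup{(2)}.}
An isomorphism $E_y(V_1)\simeq E_y(V_2)$ induces an isomorphism $V_1\otimes\cO_y\simeq V_2\otimes\cO_y$ on $X_C$.
Taking sections on $\tX$ and using Lemma~\ref{lem:cover}, we obtain an equivariant isomorphism $V_1\otimes C_y\simeq V_2\otimes C_y$.
The Noether--Deuring theorem then gives $V_1\simeq V_2$.
\end{proof}

\end{document}
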